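\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frac}{Frac}
\newcommand{\an}{\mathrm{an}}
\newcommand{\gtemp}{\pi_1^{\mathrm{temp}}}
\newcommand{\mcal}{\mathcal}
\newcommand{\Cp}{\mathbf C_p}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}

\title[Resolution of non-singularities in mixed characteristic]{Resolution of non-singularities over arbitrary nonarchimedean fields of mixed characteristic}
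\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

Let $K$ be a complete algebraically closed extension of $\Q_p$ and let $X$ be a hyperbolic curve over $K$. This article determines which points of the Berkovich space $X^{\an}$ are seen by the stable reductions of the finite \'etale covers of $X$.

The irreducible components of the stable reduction of a hyperbolic curve $Y$ correspond to a finite set $V(Y)\subset Y^{\an}$ of points of type $2$. Following E.~Lepage \cite{Lep13}, write $\widetilde V(X)$ for the union of the images of the sets $V(Y)$ under all finite \'etale covers $Y\to X$, and say that $X$ satisfies \emph{resolution of non-singularities} if $\widetilde V(X)$ contains every point of type $2$.

A.~Tamagawa asked in \cite{Tam} which closed points of the stable reduction of $X$ lie below a singular point of the stable reduction of a cover. He showed that all of them do when $X$ comes from a discretely valued field whose residue field is algebraic over $\F_p$ \cite[th.~0.2(v)]{Tam}. Lepage proved resolution of non-singularities for Mumford curves over $\overline\Q_p$ \cite[th.~2.7]{Lep13}. S.~Mochizuki and S.~Tsujimura extended this to all hyperbolic curves over $\overline\Q_p$, using only Galois covers whose degree involves $p$ and one other prime \cite[th.~A]{MT}. Apart from curves related to these by dominant maps and \'etale covers \cite[\S1]{Lep23}, this leaves out the curves over $\Cp$ whose moduli are transcendental over $\Q_p$, as well as the curves that can only be defined over larger fields.

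Over a large field there is an elementary obstruction, a case of which appears in \cite[th.~A]{MT}. Let $K_X\subset K$ be the smallest complete algebraically closed subfield over which $X$ is defined. All the covers of $X$ and their stable models are defined over $K_X$, and hence so are the points of $\widetilde V(X)$. We prove that there is no other obstruction.

\begin{thm}[{th.~\ref{main}}]\label{mainintro}
Let $X$ be a hyperbolic curve over $K$. Then $\widetilde V(X)$ is the set of points of type $2$ which are defined over $K_X$. For each such point $\xi$ and each prime $\ell\neq p$, there is a finite \'etale Galois cover of $X$, of degree of the form $p^a\ell^b$, in which all the points above $\xi$ have positive genus.
\end{thm}

\begin{cor}[{cor.~\ref{rns}}]
The curve $X$ satisfies resolution of non-singularities if and only if $K=K_X$. In particular, every hyperbolic curve over $\Cp$ satisfies it.
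\end{cor}

Nothing is assumed about the residue field or the value group of $K$, or about the reduction of $X$. One thus obtains the complete answer to Tamagawa's question in mixed characteristic.

\begin{cor}[{cor.~\ref{tamagawa}}]
Assume that $X$ is proper. A closed point of the stable reduction of $X$ lies below a node of the stable reduction of some finite \'etale cover if and only if it is rational over the residue field of $K_X$.
\end{cor}

The proof does not use the three theorems quoted above, and so gives a new proof of the one of Mochizuki and Tsujimura. It starts from an idea of Lepage (\cite[prop.~2.4]{Lep13}, \cite[\S1]{Lep23}): the radius on which a $\Z_p(1)$-torsor splits modulo $p^n$ is governed by the order of vanishing of its Hodge--Tate differential. In \cite{Lep13}, a differential with a suitable zero is found by counting dimensions over $\Q_p$, which requires the curve and the point to be rational over a finite extension of $\Q_p$. We replace this count by an argument which produces the field of definition from the zeros themselves.

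Assume $X$ proper. Call a disk of $X^{\an}$ separating if its complement becomes disconnected in some cover, and let $S\subset X(K)$ be the set of points which lie only in separating disks. A gluing construction shows that a $\mu_N$-torsor ramified at points of $S$ can be reproduced, away from these points, inside an \'etale cover of $X$. It follows that $S$ contains the zeros of every nonzero form in the $\Q_p$-vector space $\mcal W$ spanned by the Hodge--Tate differentials and by the forms $df/f$, where $f$ has its divisor in $S$. This can be applied repeatedly: if $f$ is a quotient of two nonzero forms of $\mcal W$, then $df/f$ is again in $\mcal W$. These quotients therefore generate a differential subfield of $K(X)$. We show that $X$ descends to the algebraic closure of the constants of this subfield, and that all the points of the descended curve lie in $S$. Hence $X(K_X)\subset S$, and the gluing construction then gives theorem \ref{mainintro}.

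Covers with a section over the complement of finitely many disks are constructed in \cite{OAI} for curves over $\overline\Q_p$, as a consequence of \cite{MT}. Here the implication goes in the other direction. Cyclic covers obtained by gluing and quotients by the stabilizer of an exterior component, both used in section \ref{secsep}, also appear in \cite{OAI}.

The last section treats special fibers and extends to all hyperbolic curves the reconstruction of the Berkovich space from the tempered fundamental group.

\section{Berkovich curves and their fields of definition}

Throughout, $K$ is a complete algebraically closed extension of $\Q_p$, with a real-valued absolute value and residue field $k$. Curves are smooth and connected. If $\xi$ is a point of type $2$ of a curve, the residue field $k(\xi)$ of $\mcal H(\xi)$ is the function field of a proper $k$-curve, whose genus is called the genus of $\xi$. For a hyperbolic curve $X=\overline X\setminus C$, the set $V(X)$ is defined by the stable model of the marked curve $(\overline X,C)$. It contains all the points of positive genus.

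If $\Sigma$ is a set of primes, a \emph{$\Sigma$-cover} is a connected finite \'etale cover whose Galois closure has as degree a product of primes of $\Sigma$. This class is stable under composition, Galois closure, passage to intermediate covers and passage to connected components of fiber products.

\subsection{Disks and annuli}
A \emph{disk} of a proper curve $X$ will mean a connected component of $X^{\an}\setminus\{\eta\}$, for some $\eta$ of type $2$, which is isomorphic to the open unit disk. A \emph{coordinate} on it is such an isomorphism. The disks containing a given $K$-point form a basis of neighborhoods of this point. If $X$ has positive genus, the complement of finitely many disjoint disks is a compact connected analytic domain.

We will use the following standard facts; see \cite{Ber90} and \cite{FM} for the first and \cite{ABBR} for the second.
\begin{enumerate}[(F1)]
\item A compact, Hausdorff, connected, smooth analytic curve without boundary is the analytification of a proper algebraic curve, and its finite \'etale covers are algebraic.
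\item Let $Y\to X$ be a finite morphism of proper curves and let $z$ be a coordinate on a disk of $X$. For $r\in|K^*|$ less than $1$ and close enough to $1$, the preimage of $\{r<|z|<1\}$ is a finite disjoint union of open annuli.
\item An invertible function $u$ on the open disk $\{|z|<R\}$ has constant absolute value. If $u(0)=1$, then $|u-1|\leq|z|/R$ and $|\frac{du}{dz}(0)|\leq1/R$. A function $f$ on this disk which is injective on $K$-points is an isomorphism onto an open disk of radius $|\frac{df}{dz}(0)|R$.
\end{enumerate}

We write $\kappa_N(u)$ for the $\mu_N$-torsor of $N$th roots of an invertible function $u$. Put $\lambda_N=1$ if $p\nmid N$ and $\lambda_N=|N||p|^{1/(p-1)}$ otherwise. By the binomial series, $\kappa_N(u)$ is trivial on any domain where $|u-1|<\lambda_N$.

\begin{lem}\label{split}
A $\mu_N$-torsor on $\{|z|<R\}$ is trivial on $\{|z|<\lambda_NR\}$.
\end{lem}
\begin{proof}
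On a closed disk of radius $R'<R$ with $R'\in|K^*|$, line bundles are trivial, so the torsor is $\kappa_N(u)$ with $u(0)=1$. By (F3) it is trivial on $\{|z|<\lambda_NR'\}$. The sections passing through a fixed point above $0$ are unique, so they glue as $R'$ tends to $R$.
\end{proof}

\subsection{Fields of definition}
Let $X=\overline X\setminus C$ be a hyperbolic curve of type $(g,r)$. After ordering $C$, it gives a $K$-point of the coarse moduli scheme $M_{g,r}$ over $\Q$. The pair $(\overline X,C)$ descends to an algebraically closed subfield $K_0\subset K$ if and only if this point is $K_0$-rational. We let $K_X$ be the topological closure of the smallest such subfield. It is the smallest complete algebraically closed subfield over which $X$ is defined, and it contains $\Cp$.

Schemes of isomorphisms between hyperbolic curves are finite, so an isomorphism between two such curves defined over $K_0$ is defined over $K_0$. Therefore, when $X$ is defined over $K_0$, the subfield $K_0(X)\subset K(X)$ and the subset $X(K_0)\subset X(K)$ do not depend on any choice. In characteristic $0$ the fundamental group is invariant under extension of algebraically closed base fields, so every finite \'etale cover of $X$ is then defined over $K_0$.

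\begin{dfn}
Let $X$ be a $K$-curve with a given model over a complete algebraically closed subfield $K_0$. A point $\xi\in X^{\an}$ of type $2$ is \emph{defined over $K_0$} if there is $f\in K_0(X)$ with $|f(\xi)|\leq1$ whose reduction $\tilde f\in k(\xi)$ is not in $k$. Equivalently, some $f\in K_0(X)$ maps $\xi$ to the Gauss point of $\PP^{1,\an}_K$.
\end{dfn}

Every point of type $2$ is defined over $K$.

\begin{lem}\label{defover}
Let $K_0\subset K$ be a complete algebraically closed subfield and let $X$ be a curve with a given model over $K_0$.
\begin{enumerate}[(a)]
\item If $Y\to X$ is a nonconstant morphism of curves defined over $K_0$, a point of type $2$ of $Y^{\an}$ is defined over $K_0$ if and only if its image is.
\item If $X$ is hyperbolic, every point of $\widetilde V(X)$ is defined over $K_0$.
\item If $K_0\neq K$, some point of type $2$ of $X^{\an}$ is not defined over $K_0$.
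\end{enumerate}
\end{lem}
\begin{proof}
(a) Let $y$ have image $\xi$. The residue field of $K_0(Y)$ at $y$ is a finite extension, inside $k(y)$, of the residue field of $K_0(X)$ at $\xi$. As $k$ is algebraically closed, it contains one of them if and only if it contains the other.

(b) Let $Y\to X$ be a connected finite \'etale cover. The stable model of $Y$ comes by base change from the ring of integers of $K_0$, and each component of its special fiber carries a nonconstant function which lifts to $K_0(Y)$. So the points of $V(Y)$ are defined over $K_0$, and (a) applies.

(c) By (a) it is enough to treat the projective line, with coordinate $z$. Choose $a\in K\setminus K_0$, and $r\in|K^*|$ smaller than the distance from $a$ to $K_0$. At the point defined by the closed ball of center $a$ and radius $r$, the function $(z-b)/(a-b)$ has reduction $1$ for every $b\in K_0$. Thus every nonzero element of $K_0(z)$ is the product of a constant and a function with reduction $1$, and this point is not defined over $K_0$.
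\end{proof}

The next lemma will reduce the problem to proper curves.

\begin{lem}\label{proper}
Let $X$ be a hyperbolic curve and let $\ell$ be a prime. There is a Galois $\{\ell\}$-cover $Y\to X$ such that $\overline Y$ has genus at least $2$ and $K_{\overline Y}=K_X$.
\end{lem}
\begin{proof}
If $X$ is proper, take $Y=X$. Otherwise the fundamental group of $X$ is the profinite completion of a free group in which the loops around the cusps have infinite order. Free groups are residually finite $\ell$-groups. Hence there are Galois $\{\ell\}$-covers $Y\to X$ whose ramification indices at all the cusps are as large as one wishes. Since $2g-2+r>0$, the Riemann--Hurwitz formula shows that $\overline Y$ then has genus at least $2$. The cover is defined over $K_X$, so $K_{\overline Y}\subset K_X$. Conversely, the Galois group acts on the model of $\overline Y$ over $K_{\overline Y}$, and the quotient, marked by the branch locus, is a model of $(\overline X,C)$.
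\end{proof}

\section{Separating disks}\label{secsep}

In this section and in \S\S\ref{secHT}--\ref{secdiff}, the curve $X$ is proper of genus at least $2$, and $\Sigma$ is a set of primes containing $p$ and a prime $\ell\neq p$. We use the same letter for a curve and for its analytification.

\begin{dfn}
A disk $D$ of $X$ is \emph{separating} if the preimage of $X\setminus D$ in some $\Sigma$-cover of $X$ is disconnected. We denote by $S$ the set of $x\in X(K)$ such that every disk containing $x$ is separating.
\end{dfn}

A disk which is not separating does not meet $S$, and every point of $X(K)\setminus S$ lies in such a disk. In particular $S$ is closed in $X(K)$. We do not know yet that $S$ is nonempty.

\subsection{Covers of a non-separating disk}

\begin{prop}\label{disks}
Let $D$ be a disk of $X$ which is not separating and let $\pi:Y\to X$ be a $\Sigma$-cover. Then every connected component $W$ of $\pi^{-1}(D)$ is isomorphic to an open disk.
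\end{prop}
\begin{proof}
The set $E=\pi^{-1}(X\setminus D)$ is connected by assumption. Moreover,
\begin{equation}\label{notorsor}
\text{a $\mu_\ell$-torsor on $Y$ which is trivial on $E$ is trivial.}
\end{equation}
Indeed, a nontrivial one would be connected, hence a $\Sigma$-cover of $X$, and the preimage of $X\setminus D$ in it would consist of $\ell$ disjoint copies of $E$.

Let $z$ be a coordinate on $D$ and choose $r$ as in (F2). Let $Q$ be the compact subset $\{|z|\leq r\}$ of $W$, so that $W\setminus Q$ is a disjoint union of open annuli $A_1,\dots,A_m$, with $m\geq1$. The open set $Y\setminus Q$ is the union of $E$, of the $A_i$, and of the components of $\pi^{-1}(D)$ other than $W$. On each of these annuli and components $|z|$ takes values arbitrarily close to $1$, so each of them has a limit point in $E$. Hence $Y\setminus Q$ is connected. We have covered $Y$ by two connected open sets, $W$ and $Y\setminus Q$, with intersection $A_1\sqcup\dots\sqcup A_m$.

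If $m\geq2$, glue the trivial $\mu_\ell$-torsors on these two sets by a nontrivial root of unity along $A_1$ and by the identity along the other annuli. The result contradicts \eqref{notorsor}. So $m=1$.

Write $A_1=\{a<|w|<b\}$, where the parameter $w$ is chosen so that $|z|$ increases with $|w|$. Glue to $W$, along $A_1$, the open disk $\Delta=\{|w|>a\}\cup\{\infty\}$. By (F1) this gives a proper curve $P$. Suppose that $P$ has positive genus, and choose a nontrivial $\mu_\ell$-torsor on it. This torsor is trivial on $\Delta$ by lemma \ref{split}. It is nontrivial on $W$, because $W\cap\Delta=A_1$ is connected. Gluing its restriction to $W$ with the trivial torsor on $Y\setminus Q$ contradicts \eqref{notorsor} again. Therefore $P\simeq\PP^1$, and $W$ is the complement of a closed disk in $P$.
\end{proof}

\subsection{Torsors ramified at points of $S$}

\begin{lem}\label{sheet}
Let $D_1,\dots,D_n$ be disjoint separating disks, with $n\geq1$, and let $U$ be the complement of their union. There are a $\Sigma$-cover $Y\to X$ and a section $s:U\to Y$ such that $Y\setminus s(U)$ is connected.
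\end{lem}
\begin{proof}
Choose a Galois $\Sigma$-cover $\pi:Y'\to X$, with group $G$, such that $\pi^{-1}(X\setminus D_i)$ is disconnected for every $i$. Consider the following finite bipartite graph. Its black vertices are the components of $\pi^{-1}(U)$, its white vertices are the components of the $\pi^{-1}(D_i)$, and a white vertex is joined to the black vertices which meet its closure. A union of these components is connected if and only if the corresponding full subgraph is connected. In particular the whole graph is connected.

The group $G$ acts transitively on the white vertices above $D_i$. If one of them had a single neighbor, all of them would. Removing them would then leave a connected graph, contrary to the choice of $Y'$. So every white vertex has at least two neighbors.

Fix a black vertex $U_0$ and choose a black vertex $U_1$ at maximal distance from it. Then $U_1\neq U_0$. A shortest path from $U_0$ to any black vertex other than $U_1$ avoids $U_1$, and every white vertex has a neighbor other than $U_1$. Hence $Y'\setminus U_1$ is connected.

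Let $H\subset G$ be the stabilizer of $U_1$ and put $Y=Y'/H$. Since $U_1\to U$ is Galois with group $H$, the image of $U_1$ in $Y$ maps isomorphically onto $U$. Its complement is the image of $Y'\setminus U_1$, so it is connected.
\end{proof}

Because the complement of the sheet is connected, the residues of a ramified torsor can cancel each other through it. This is the content of the next proposition.

\begin{prop}\label{extension}
Let $T\subset S$ be finite, let $Z$ be an algebraic $\mu_N$-torsor on $X\setminus T$, and let $F$ be a compact subset of $X^{\an}\setminus T$. There are a $\Sigma$-cover $Y\to X$, a $\mu_N$-torsor $Z'$ on the whole of $Y$, and a section $s$ of $Y\to X$ over an open neighborhood of $F$, such that $s^*Z'\simeq Z$ on this neighborhood.
\end{prop}
\begin{proof}
We may assume that $T$ is not empty. At the generic point, $Z=\kappa_N(f)$ for some $f\in K(X)^*$ whose orders outside $T$ are divisible by $N$. The integers $m_t=\ord_tf$ therefore satisfy $\sum_{t\in T}m_t\equiv0\bmod N$.

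For $t\in T$, choose a disk $D_t\ni t$ with a coordinate $z_t$ vanishing at $t$. We take these disks small enough that they are disjoint from each other and from $F$, and that $f/z_t^{m_t}$ is the $N$th power of an invertible function on $D_t$. Then $Z\simeq\kappa_N(z_t^{m_t})$ on $D_t\setminus\{t\}$.

Choose $\varepsilon\in|K^*|$ with $\varepsilon<\lambda_N$. The disks $\{|z_t|<\varepsilon\}$ are separating, because $T\subset S$. Let $U$ be the complement of their union, and let $Y$ and $s:U\to Y$ be given by lemma \ref{sheet}. Put
\[
\Omega=Y\setminus s\Big(X\setminus\bigcup_tD_t\Big).
\]
This open set is the union of the connected set $Y\setminus s(U)$ and of the annuli $s(\{\varepsilon\leq|z_t|<1\})$, each of which meets the closure of $Y\setminus s(U)$. Hence $\Omega$ is connected.

For each $t$, let $\Delta_t$ be the open disk $\{|z_t|>\varepsilon\}\cup\{\infty_t\}$ in a projective line with coordinate $z_t$. Glue it to $\Omega$ along $s(\{\varepsilon<|z_t|<1\})$, and call $P$ the resulting connected smooth curve. The gluing annulus leaves every compact subset of $\Omega$ as $|z_t|\to1$, and every compact subset of $\Delta_t$ as $|z_t|\to\varepsilon$, so $P$ is Hausdorff. For $\varepsilon<r<1$, it is covered by the compact set $Y\setminus s(X\setminus\bigcup_t\{|z_t|\leq r\})$ and by the closed disks $\{|z_t|\geq r\}$ of the $\Delta_t$. By (F1), $P$ is a proper algebraic curve.

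The divisor $\sum_tm_t[\infty_t]$ of $P$ has degree divisible by $N$, and $\Pic^0(P)$ is divisible. So there is $h\in K(P)^*$ whose divisor is congruent to $-\sum_tm_t[\infty_t]$ modulo $N$. It defines a $\mu_N$-torsor $Z_P$ on $P\setminus\{\infty_t\}_{t\in T}$. All the orders of the meromorphic function $h/z_t^{m_t}$ on $\Delta_t$, including the order at $\infty_t$, are divisible by $N$. Hence the difference of $Z_P$ and $\kappa_N(z_t^{m_t})$ extends to a torsor on $\Delta_t$. By lemma \ref{split}, applied with the parameter $1/z_t$, this difference is trivial where $|z_t|>\varepsilon/\lambda_N$. On the nonempty annulus $A_t=\{\varepsilon/\lambda_N<|z_t|<1\}\subset D_t$ we therefore have
\[
s^*Z_P\simeq\kappa_N(z_t^{m_t})\simeq Z.
\]

Finally, let $U^\circ=X\setminus\bigcup_t\{|z_t|\leq\varepsilon/\lambda_N\}$. This is an open neighborhood of $F$ contained in $U$. The open sets $s(U^\circ)$ and $\Omega$ cover $Y$, and their intersection is the disjoint union of the $s(A_t)$. We obtain $Z'$ by gluing $Z$, transported to $s(U^\circ)$, with the restriction of $Z_P$ to $\Omega$.
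\end{proof}

The torsor $Z'$ is algebraic by (F1). If $N$ is a product of primes of $\Sigma$, its connected components are $\Sigma$-covers of $X$.

\subsection{Splitting radii}
Let $D$ be a disk with a coordinate $z$. The \emph{splitting radius} at $x\in D(K)$ of a torsor on $D$ is the largest $r\leq1$ such that the torsor is trivial on $\{|z-z(x)|<r\}$. The computation in the next proof is an elementary case of the radiality results of \cite{Tem}.

\begin{prop}\label{radius}
Let $D$ be a disk of $X$ which is not separating, let $T\subset S$ be finite, and let $Z$ be an algebraic $\mu_{p^n}$-torsor on $X\setminus T$. The splitting radius of $Z$ is the same at all points of $D(K)$.
\end{prop}
\begin{proof}
The closure of $D$ is the union of $D$ and a point of type $2$, so it does not meet $T$. Apply proposition \ref{extension} to this closure. As $s(D)$ is a connected component of the preimage of $D$ in $Y$, a connected component $W$ of $Z_{|D}$ is isomorphic to a component of the preimage of $D$ in a $\Sigma$-cover of $X$. By proposition \ref{disks}, $W$ is an open disk. Let $w$ be a parameter on it.

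The map $\pi:W\to D$ is a finite \'etale Galois cover, with group $G$ say, and it has the same splitting radii as $Z$. If $G$ is trivial, these radii are all equal to $1$. Otherwise, the functions $dz/dw$ and $\sigma^*w-w$, for $\sigma\in G\setminus\{1\}$, have no zero on $W$. By (F3) they have constant absolute values $\delta$ and $d_\sigma$. Put $d=\min_{\sigma\neq1}d_\sigma$. The fibers of $\pi$ are the orbits of $G$, so $\pi$ is injective on an open subdisk of $W$ if and only if the radius of this subdisk is at most $d$.

Let $x\in D(K)$. By (F3), the open disk of radius $d$ around a preimage of $x$ maps isomorphically onto the open disk of radius $\delta d$ around $x$. Conversely, a section of $\pi$ over the open disk of radius $r$ around $x$ has as image an open disk of radius $r/\delta$ on which $\pi$ is injective, so that $r\leq\delta d$. The splitting radius at $x$ is therefore $\delta d$.
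\end{proof}

\section{Resolution of non-singularities}

\subsection{Zeros of logarithmic differentials}\label{secHT}
Write $H^1(X,\Z_p(1))=\varprojlim_nH^1(X,\mu_{p^n})$. The Hodge--Tate map
\[
\HT:H^1(X,\Z_p(1))\to H^0(X,\Omega^1_X)
\]
is $\Z_p$-linear and has the following two properties.
\begin{enumerate}[(H1)]
\item Its image spans $H^0(X,\Omega^1_X)$ over $K$.
\item Let $c=(c_n)$ and let $u$ be an invertible function on a closed disk $\Delta\subset X$ such that $c_{n|\Delta}=\kappa_{p^n}(u)$ for all $n$. Then $\HT(c)_{|\Delta}=du/u$.
\end{enumerate}
Both hold over any complete algebraically closed extension of $\Q_p$. Indeed, $\HT\otimes K$ is the edge map of the Hodge--Tate spectral sequence \cite[th.~3.20]{Sch}, which is onto since $H^2(X,\mcal O_X)=0$. Property (H2) is the compatibility with Kummer theory of \cite[lem.~3.24]{Sch}.

The following lemma is taken from \cite[\S1]{Lep23}. We recall the argument.

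\begin{lem}\label{localunit}
Let $c=(c_n)\in H^1(X,\Z_p(1))$ and $x\in X(K)$. On some closed disk around $x$ there is an invertible function $u$ such that $u(x)=1$ and $c_n=\kappa_{p^n}(u)$ for all $n$.
\end{lem}
\begin{proof}
On a fixed closed disk around $x$, write $c_n=\kappa_{p^n}(u_n)$ with $u_n(x)=1$. Then $u_{n+1}=u_nv_n^{p^n}$, where $v_n$ is invertible and can be chosen with $v_n(x)=1$. By (F3) there is a smaller closed disk on which $|v_n-1|\leq|p|^2$ for all $n$. There $|v_n^{p^j}-1|\leq|p|^{j+2}$, so the sequence $(u_n)$ converges. Its limit satisfies $u=u_n\big(\prod_{m\geq n}v_m^{p^{m-n}}\big)^{p^n}$ for every $n$.
\end{proof}

\begin{dfn}
We denote by $\mcal W$ the $\Q_p$-vector space of rational differential forms on $X$ spanned by the image of $\HT$ and by the forms $df/f$, where $f\in K(X)^*$ has all its zeros and poles in $S$.
\end{dfn}

\begin{prop}\label{zeros}
The zeros and poles of a nonzero form $\omega\in\mcal W$ lie in $S$.
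\end{prop}
\begin{proof}
This is clear for the poles. After multiplying $\omega$ by a power of $p$, write
\[
\omega=\HT(c)+\sum_ia_i\frac{df_i}{f_i},\qquad c\in H^1(X,\Z_p(1)),\quad a_i\in\Z_p,
\]
where the divisors of the $f_i$ are supported in a finite set $T\subset S$. Let $Z_n$ be the $\mu_{p^n}$-torsor on $X\setminus T$ with class $c_n+\sum_ia_i\kappa_{p^n}(f_i)$.

Near any $x\in X(K)\setminus T$ there is an invertible function $u_x$ such that
\[
u_x(x)=1,\qquad du_x/u_x=\omega,\qquad Z_n\simeq\kappa_{p^n}(u_x)\quad\text{for all }n.
\]
To get it, multiply the function of lemma \ref{localunit} by $\prod_i\exp\big(a_i\log(f_i/f_i(x))\big)$, on a disk where $|f_i/f_i(x)-1|\leq|p|^2$ for all $i$, and use (H2).

Suppose that $\omega$ vanishes at a point $x\notin S$. Let $D\ni x$ be a disk which is not separating, let $z$ be a coordinate on $D$ vanishing at $x$, and write $\omega=h\,dz$. By proposition \ref{radius}, the splitting radius of $Z_n$ has a constant value $\rho_n$ on $D(K)$.

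Since $h(x)=0$, the function $u_x-1$ vanishes to order at least $2$ at $x$, so $|u_x-1|\leq M|z|^2$ near $x$ for some $M>0$. The torsor $Z_n$ is trivial where $|u_x-1|<\lambda_{p^n}$. Hence there is $M'>0$ such that
\begin{equation}\label{lower}
\rho_n\geq M'|p|^{n/2}\quad\text{for all large }n.
\end{equation}
Now choose $x'\in D(K)$ with $h(x')\neq0$, and an open disk around $x'$, of radius $r_0$, on which $u_{x'}$ has the above properties. On the open disk of radius $\min(r_0,\rho_n)$ around $x'$ one has $u_{x'}=v^{p^n}$ with $v$ invertible, so that $\omega=p^n\,dv/v$. By (F3),
\[
|h(x')|\leq\frac{|p|^n}{\min(r_0,\rho_n)}.
\]
By \eqref{lower} the right-hand side tends to $0$, which is a contradiction.
\end{proof}

\subsection{A differential subfield of $K(X)$}\label{secdiff}
By (H1) the space $\mcal W$ is not zero. Fix a nonzero $\omega_0\in\mcal W$, and let $\partial$ be the $K$-derivation $f\mapsto df/\omega_0$ of $K(X)$. Its kernel is $K$. Put
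\[
\mcal E=\{\omega/\omega_0:\omega\in\mcal W\}\subset K(X).
\]
This is a $\Q_p$-vector space containing $1$. Let $\mcal B$ be the $\Q_p$-algebra that it generates. By proposition \ref{zeros}, a nonzero element of $\mcal E$ has its zeros and poles in $S$. Thus
\begin{equation}\label{dlog}
df/f\in\mcal W\quad\text{for every }f\in\mcal E\setminus\{0\}.
\end{equation}
In other words $\partial f/f\in\mcal E$, and so $\partial f\in\mcal B$. It follows that $\partial\mcal B\subset\mcal B$.

\begin{lem}\label{algebra}
The zeros and poles of a nonzero element of $\mcal B$ lie in $S$.
\end{lem}
\begin{proof}
This is again clear for the poles. Let $x\in X(K)\setminus S$, and let $\Delta$ be a closed disk around $x$, with parameter $z$, which does not meet $S$. Give the space of regular forms on $\Delta$ the norm $\|h\,dz\|=\sup_\Delta|h|$, and let $\overline{\mcal W}$ be the closure of $\mcal W$ in it. It is a $\Q_p$-vector space. If $h\,dz\in\mcal W$, then $h$ is zero or invertible on $\Delta$ by proposition \ref{zeros}, so $|h(x)|=\|h\,dz\|$. This equality passes to the closure. Hence a form of $\overline{\mcal W}$ which vanishes at $x$ is zero.

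Let $f\in\mcal E$. For small $a\in\Q_p^*$, the function $1+af$ is a nonzero element of $\mcal E$. By \eqref{dlog}, $\mcal W$ contains
\[
\frac{d(1+af)}{1+af}=\sum_{j\geq1}(-1)^{j-1}a^jf^{j-1}df,
\]
where the series converges on $\Delta$. We deduce by induction on $j$ that $f^{j-1}df\in\overline{\mcal W}$: subtract the first $j-1$ terms, divide by $a^j$ and let $a$ tend to $0$. Thus $d(f^j)\in\overline{\mcal W}$ for all $f\in\mcal E$ and $j\geq1$. By polarization, a product of $j$ elements of $\mcal E$ is a $\Q$-linear combination of $j$th powers of elements of $\mcal E$. Therefore $db\in\overline{\mcal W}$ for every $b\in\mcal B$.

If now $b\in\mcal B$ vanishes at $x$, so does the form $d(b^2)=2b\,db\in\overline{\mcal W}$. This form is then zero, so $b$ is constant and $b=0$.
\end{proof}

\begin{thm}\label{points}
One has $X(K_X)\subset S$.
\end{thm}
\begin{proof}
Let $L$ be the algebraic closure of $\Frac\mcal B$ in $K(X)$. Since $\mcal B$ is stable under $\partial$ and the characteristic is $0$, the field $L$ is stable under $\partial$. The field $K_0=L\cap K$ is algebraically closed.

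\emph{The fields $L$ and $K$ generate $K(X)$.} By (H1), and because $X$ has genus at least $2$, the space $\mcal E$ contains a nonconstant function $f$. So $LK$ is the function field of a proper curve $X'$, with a finite morphism $X\to X'$. The form $\omega_0=df/\partial f$ is the pullback of a rational form on $X'$. The same then holds for all elements of $\mcal W=\mcal E\omega_0$ and, by (H1), for all regular forms on $X$. In characteristic $0$, a rational form whose pullback is regular is itself regular. Hence the genus of $X'$ is at least that of $X$, and the Riemann--Hurwitz formula shows that $X\to X'$ has degree $1$.

\emph{They are linearly disjoint over $K_0$.} This is a classical property of differential fields. Let $a_1,\dots,a_m\in K$ be a minimal family which is linearly dependent over $L$, and write $\sum_ia_if_i=0$ with $f_i\in L$ and $f_1=1$. Applying $\partial$ gives the shorter relation $\sum_{i\geq2}a_i\partial f_i=0$. So all the $\partial f_i$ vanish, the $f_i$ lie in $K_0$, and the family is dependent over $K_0$.

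Choose finitely many elements of $L$ which generate $K(X)$ over $K$, and let $L_1$ be the field that they generate over $K_0$. Then $L$ and $L_1K=K(X)$ are linearly disjoint over $L_1$, so $L=L_1$. Therefore $L$ is the function field of a proper $K_0$-curve whose base change to $K$ is $X$. In other words, $X$ is defined over $K_0$ and $L=K_0(X)$.

Let $x\in X(K_0)$. The valuation $\ord_x$ is nontrivial on $L$. As $L$ is algebraic over $\Frac\mcal B$, it is nontrivial on $\Frac\mcal B$. So $x$ is a zero or a pole of a nonzero element of $\mcal B$, and $x\in S$ by lemma \ref{algebra}.

The topological closure $\widehat K_0$ of $K_0$ in $K$ contains $K_X$, and $X(K_0)$ is dense in $X(\widehat K_0)$ by continuity of roots. Since $S$ is closed, it contains $X(\widehat K_0)$, and hence $X(K_X)$.
\end{proof}

\subsection{The points of $\widetilde V(X)$}

\begin{thm}\label{main}
Let $X$ be a hyperbolic curve over $K$, not necessarily proper, and let $\Sigma$ be a set of primes containing $p$ and at least one other prime. For a point $\xi\in X^{\an}$ of type $2$, the following are equivalent:
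\begin{enumerate}[(i)]
\item $\xi$ is defined over $K_X$;
\item $\xi\in\widetilde V(X)$;
\item there is a Galois $\Sigma$-cover of $X$ in which all the points above $\xi$ have positive genus.
\end{enumerate}
\end{thm}
\begin{proof}
Points of positive genus of a cover $Y$ lie in $V(Y)$, so (iii) implies (ii). By lemma \ref{defover}(b), (ii) implies (i).

Assume (i), and choose $\ell\in\Sigma\setminus\{p\}$. It is enough to find a $\Sigma$-cover with one point of positive genus above $\xi$. Indeed, its Galois closure then has such a point by L\"uroth's theorem, and the Galois group is transitive on the fiber of $\xi$. Let $Y\to X$ be as in lemma \ref{proper}. A point of $Y$ above $\xi$ is defined over $K_X=K_{\overline Y}$, and a $\Sigma$-cover of $\overline Y$ restricts to a $\Sigma$-cover of $X$. So we may assume that $X$ is proper.

Choose $f\in K_X(X)$ whose reduction $\tilde f\in k(\xi)$ is not constant. For all but finitely many $\alpha\in k$, every zero of $\tilde f-\alpha$ has multiplicity equal to the inseparable degree of $\tilde f$, which is prime to $\ell$. Choose four distinct such elements in $\overline\F_p$, lift them to $a_1,\dots,a_4\in\Cp\subset K_X$, and put $h=\prod_i(f-a_i)$. The reduction $\tilde h$ has at least four zeros of multiplicity prime to $\ell$. So $k(\xi)(\tilde h^{1/\ell})$ is an extension of $k(\xi)$ of degree $\ell$, totally ramified at four or more places. Its genus $g'$ satisfies $2g'-2\geq-2\ell+4(\ell-1)\geq0$.

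The divisor of $h$ is supported in $X(K_X)$, hence in $S$ by theorem \ref{points}. Apply proposition \ref{extension} to $\kappa_\ell(h)$ and $F=\{\xi\}$. Let $y$ be a point of $Z'$ above $s(\xi)$. The field $\mcal H(y)$ contains an $\ell$th root of $h$, so $k(y)$ contains $k(\xi)(\tilde h^{1/\ell})$, and $y$ has positive genus. The connected component of $Z'$ containing $y$ is the required $\Sigma$-cover.
\end{proof}

\begin{cor}\label{rns}
A hyperbolic curve $X$ over $K$ satisfies resolution of non-singularities if and only if $K=K_X$. This is always the case when $K=\Cp$.
\end{cor}
\begin{proof}
Combine theorem \ref{main} with lemma \ref{defover}(c), and recall that $\Cp\subset K_X$.
\end{proof}

\begin{rem}
The assumption on $\Sigma$ cannot be weakened in theorem \ref{main}. If $p\notin\Sigma$, every $\Sigma$-cover is trivial over a disk without cusps \cite[th.~6.3.2]{Ber93}, so no point of such a disk satisfies (iii).

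For $\Sigma=\{p\}$, take $X=\PP^1\setminus\{0,1,\infty\}$ and let $\xi$ be the Gauss point. A connected cyclic cover of degree $p$ is given by a $p$th root of a function $z^a(1-z)^b$ whose reduction is not a $p$th power, so its inertia group at $\xi$ is the whole group. In a Galois cover whose group $G$ is a $p$-group, the inertia group of a point $y$ above $\xi$ thus maps onto every quotient of $G$ of order $p$, and is equal to $G$. Then $k(y)/k(\xi)$ is purely inseparable, and $y$ has genus $0$.

We do not know whether $\{p\}$-covers suffice for the weaker condition (ii). The method says nothing in equal characteristic $p$.
\end{rem}

\section{Special fibers and tempered fundamental groups}

\subsection{Vertical components}
Let $k_X\subset k$ be the residue field of $K_X$.

\begin{prop}\label{vertical}
Let $X$ be a hyperbolic curve over $K$. Let $\mcal X$ be a semistable model of $\overline X$ obtained by base change from a semistable model $\mcal X_0$ over the ring of integers of $K_X$, for instance the stable marked model. A point $x\in\mcal X(k)$ is the specialization of a point of $\widetilde V(X)$ if and only if $x\in\mcal X_0(k_X)$.
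\end{prop}
\begin{proof}
Suppose that $x$ is not $k_X$-rational, and let $\xi$ be a point of type $2$ specializing to $x$. The image of $x$ in $\mcal X_0$ is a generic point of the special fiber. The local ring of $\mcal X_0$ at this point is a valuation ring of $K_X(X)$. It is dominated by the valuation ring $\{f\in K_X(X):|f(\xi)|\leq1\}$, so the two are equal. Every such $f$ is thus regular at $x$, and its reduction at $\xi$ is the constant $f(x)\in k$. So $\xi$ is not defined over $K_X$, and $\xi\notin\widetilde V(X)$.

If $x$ is $k_X$-rational, lift it to $x_0\in\overline X(K_X)$. The points specializing to $x$ form an open neighborhood of $x_0$ in $\overline X^{\an}$. By the Riemann--Roch theorem there is $f\in K_X(X)$ whose only zero is $x_0$. By compactness, this neighborhood contains $\{|f|\leq|a|\}$ for $a\in K_X^*$ small enough. A preimage of the Gauss point under $f/a$ then specializes to $x$. It is defined over $K_X$, so it lies in $\widetilde V(X)$ by theorem \ref{main}.
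\end{proof}

When $K=K_X$, this applies to every closed point of the special fiber of every semistable model. For the next statement, recall that a finite \'etale cover of proper hyperbolic curves extends to a morphism of their stable models.

\begin{cor}\label{tamagawa}
Let $X$ be a proper hyperbolic curve over $K$, with stable model $\mcal X$, and let $x\in\mcal X(k)$. The following are equivalent:
\begin{enumerate}[(i)]
\item $x$ is rational over $k_X$;
\item the stable reduction of some connected finite \'etale cover of $X$ has an irreducible component which is contracted to $x$;
\item the stable reduction of some connected finite \'etale cover of $X$ has a node above $x$.
\end{enumerate}
\end{cor}
\begin{proof}
The equivalence of (i) and (ii) is proposition \ref{vertical}. The stable reduction of a cover is connected and maps onto $\mcal X_k$. So a contracted component meets another component, and (ii) implies (iii). Finally, the morphism of stable reductions is defined over the algebraically closed field $k_X$. The nodes and their images are therefore $k_X$-rational, and (iii) implies (i).
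\end{proof}

\begin{rem}
The field $k_X$ cannot be read on the stable reduction of $X$. Let $\tau\in K$ be a unit whose reduction $\tilde\tau$ is transcendental over $\F_p$, let $a\in\overline\Q_p$ be a unit whose reduction is not $1$, and let $m\geq1$. The stable reduction of $X=\PP^1\setminus\{0,1,\infty,a+p^m\tau\}$ is defined over $\overline\F_p$. However large $m$ is, $k_X$ is the algebraic closure of $\F_p(\tilde\tau)$, and every point of $\PP^1(k_X)$ is the specialization of a point of $\widetilde V(X)$.
\end{rem}

\subsection{The tempered fundamental group}
We use two results of Lepage. The tempered fundamental group of a curve is unchanged by an extension of complete algebraically closed base fields \cite{Lep10}. Moreover, for hyperbolic curves which satisfy resolution of non-singularities, an isomorphism of tempered fundamental groups induces a canonical homeomorphism between the Berkovich spaces of their compactifications (\cite[th.~3.10]{Lep13} over $\overline\Q_p$, and \cite[\S4]{Lep23} over any complete algebraically closed extension of $\Q_p$).

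\begin{cor}
For $i=1,2$, let $X_i$ be a hyperbolic curve over a complete algebraically closed extension $K_i$ of $\Q_p$, and let $X_{i,0}$ be its model over $K_{X_i}$. Every isomorphism $\gtemp(X_1)\simeq\gtemp(X_2)$ induces a canonical homeomorphism $\overline X_{1,0}^{\an}\simeq\overline X_{2,0}^{\an}$.
\end{cor}
\begin{proof}
One has $\gtemp(X_i)\simeq\gtemp(X_{i,0})$, and $X_{i,0}$ satisfies resolution of non-singularities by corollary \ref{rns}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABBR} O.~Amini, M.~Baker, E.~Brugall\'e and J.~Rabinoff, \emph{Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta}, Res. Math. Sci. \textbf{2} (2015), art.~7.

\bibitem{Ber90} V.~G. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem{Ber93} V.~G. Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993), 5--161.

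\bibitem{FM} J.~Fresnel and M.~Matignon, \emph{Sur les espaces analytiques quasi-compacts de dimension 1 sur un corps valu\'e complet ultram\'etrique}, Ann. Mat. Pura Appl. \textbf{145} (1986), 159--210.

\bibitem{Lep10} E.~Lepage, \emph{Tempered fundamental group and metric graph of a Mumford curve}, Publ. Res. Inst. Math. Sci. \textbf{46} (2010), 849--897.

\bibitem{Lep13} E.~Lepage, \emph{Resolution of nonsingularities for Mumford curves}, Publ. Res. Inst. Math. Sci. \textbf{49} (2013), 861--891; arXiv:1111.5342. Statement numbers refer to the published version.

\bibitem{Lep23} E.~Lepage, \emph{Resolution of non-singularities and the absolute anabelian conjecture}, preprint, 2023, arXiv:2306.07058.

\bibitem{MT} S.~Mochizuki and S.~Tsujimura, \emph{Resolution of nonsingularities, point-theoreticity, and metric-admissibility for $p$-adic hyperbolic curves}, RIMS preprint, version of March 2024.

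\bibitem{OAI} OpenAI, \emph{\'Etale covers with a prescribed exterior sheet}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Sch} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012, International Press, 2013, 193--227.

\bibitem{Tam} A.~Tamagawa, \emph{Resolution of nonsingularities of families of curves}, Publ. Res. Inst. Math. Sci. \textbf{40} (2004), 1291--1336.

\bibitem{Tem} M.~Temkin, \emph{Metric uniformization of morphisms of Berkovich curves}, Adv. Math. \textbf{317} (2017), 438--472.

\end{thebibliography}

\end{document}
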